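\documentclass[12pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{AssumptionD}{Assumption (D)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textbf{Entire solutions of Monge-Amp\`ere equations: finite dimensionality, sharpness, and stability}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorem of J\"orgens, Calabi and Pogorelov, the entire convex solutions of $\det D^2u=1$ form a family of dimension $n(n+3)/2$. We prove that the space of all entire convex solutions remains finite dimensional when the right-hand side is any measurable function bounded between two positive constants. More generally, it may be any measure that is doubling on large ellipsoids, so atoms and holes are allowed. No growth condition is imposed on the solutions. The dimension is at least $n(n+3)/2$, and is bounded above in terms of $n$ and the doubling constant.

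The result is sharp in two respects. For smooth radial densities bounded between positive constants the dimension can be arbitrarily large, and it can be infinite if these bounds deteriorate at infinity, however slowly. Finally, for $n\ge3$, we show that perturbing a non-degenerate density by a measure of finite total variation does not change the space of solutions up to homeomorphism.
\end{abstract}

\tableofcontents

\section{Introduction}

The basic rigidity result for the Monge-Amp\`ere equation is the theorem of J\"orgens \cite{J}, Calabi \cite{Ca} and Pogorelov \cite{P}: every convex solution of $\det D^2u=1$ in $\R^n$ is a quadratic polynomial. In particular, the solutions form a manifold of dimension $n(n+3)/2$.

Let $n\ge2$, and let $\M u$ denote the Monge-Amp\`ere measure of a convex function $u$. For a locally finite Borel measure $\nu\ge0$ we consider
\[
\Sol(\nu)=\{u:\R^n\to\R \text{ convex}:\ \M u=\nu\},
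\]
with the topology of locally uniform convergence. We write $\Sol(f)$ when $\nu=f\ud x$.

Much is known when $\nu$ is asymptotically constant or periodic. Caffarelli-Li \cite{CL03} treated compactly supported perturbations of a constant, Bao-Li-Zhang \cite{BLZ} decaying perturbations, and Jin-Xiong \cite{JX} isolated singularities. Periodic data were treated by Caffarelli-Li \cite{CL04}, Li-Lu \cite{LL} and, for arbitrary periodic measures, Jin-Li-Tran-Tu \cite{JLTT}; see \cite{TZ,QB} for asymptotically periodic data. In each case the solutions are described through a quadratic polynomial to which they are asymptotic.

The natural class for the regularity theory is much larger:
\begin{equation}\label{eq:nondeg}
0<\lambda\le f\le\Lambda<\infty .
\end{equation}
Jin-Tu-Xiong \cite{JTX1} recently proved sharp Alexandrov estimates around any convex background whose density satisfies \eqref{eq:nondeg}. In \cite{JTX2} they used them to classify, for $n\ge3$, the entire solutions whose measure is at finite total variation distance from Lebesgue measure. There the background is a quadratic polynomial, and this leaves the question of what the entire backgrounds satisfying \eqref{eq:nondeg} are. They need not be asymptotic to any polynomial. Chou-Wang \cite{CW} proved that there are infinitely many of them; see also Jian-Wang \cite{JW}. To our knowledge, no upper bound on the size of $\Sol(f)$ has been available under \eqref{eq:nondeg} alone.

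\subsection{Main results}

For an ellipsoid $E$, let $tE$ be its dilation by the factor $t$ about its center. We work under the following hypothesis.

\begin{AssumptionD}
The measure $\nu$ is not zero, and there are $b\ge1$ and $r_0\ge0$ such that $\nu(E)\le b\,\nu(\frac12E)$ for every open ellipsoid $E$ containing a ball of radius $r_0$.
\end{AssumptionD}

For $r_0=0$ this is the doubling condition of Caffarelli \cite{C91}. It holds under \eqref{eq:nondeg}, with $b=2^n\Lambda/\lambda$. Taking $r_0>0$ admits singular measures. For instance, suppose that every ball of some radius $\rho$ has mass between $m_1>0$ and $m_2$. Integrating over the centers of these balls gives (D) with $r_0=4\rho$ and $b=8^nm_2/m_1$.

Throughout, $\dim$ is the topological dimension, and $\|w\|_*=\sup_{\R^n}e^{-|x|}|w(x)|$.

\begin{Theorem}\label{thm:main}
Let $n\ge2$ and let $\nu$ satisfy (D). Then $\Sol(\nu)$ is locally compact, and
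\begin{equation}\label{eq:main}
\frac{n(n+3)}{2}\le\dim\Sol(\nu)\le D,
\end{equation}
where the integer $D$ depends only on $n$ and $b$. Moreover, every $u\in\Sol(\nu)$ has polynomial growth, and for $0<\eps<1$ every compact set $\K\subset\Sol(\nu)$ is covered by $C_\K\,\eps^{-D}$ balls of radius $\eps$ in the norm $\|\cdot\|_*$.
\end{Theorem}

The lower bound is attained by Lebesgue measure. The upper bound is a nonlinear counterpart of the theorem of Colding-Minicozzi \cite{CM} on harmonic functions of polynomial growth, except that here no growth is assumed. It implies that a solution is determined by finitely many numbers.

\begin{Corollary}\label{cor:moments}
Under the assumptions of Theorem \ref{thm:main}, there are $\chi_1,\dots,\chi_{2D+1}\in L^1(\R^n,e^{|x|}\ud x)$ such that two solutions $u,v\in\Sol(\nu)$ coincide whenever $\int u\chi_i=\int v\chi_i$ for all $i$.
\end{Corollary}

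These results apply to equations with infinitely many isolated singularities, $\M u=\sum_i m_i\delta_{y_i}$. Here $\{y_i\}$ may be any uniformly discrete and relatively dense set, and the $m_i$ may be any numbers bounded between positive constants. The sets $\partial u(y_i)$ then tile $\R^n$ by convex cells of volumes $m_i$, and Theorem \ref{thm:main} says that such tilings exist and depend on finitely many parameters.

Some hypothesis is needed, since $\Sol(\delta_0)$ contains the support function of every convex body of volume one. The next theorem shows that the bound in \eqref{eq:main} must depend on $b$, and that \eqref{eq:nondeg} is exactly the borderline among pointwise bounds of this form.

\begin{Theorem}\label{thm:sharp}
Let $n\ge2$.
\begin{itemize}
\item[(i)] For every $m$ there is a smooth radial function $f$, bounded between two positive constants, with $\dim\Sol(f)\ge m$.
\item[(ii)] Let $\omega(r)\to\infty$ as $r\to\infty$. There is a smooth positive radial function $f$ such that $\omega(|x|)^{-1}\le f(x)\le\omega(|x|)$ for all large $|x|$, and $\dim\Sol(f)=\infty$.
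\end{itemize}
\end{Theorem}

Finally, the space of solutions is stable under the perturbations studied in \cite{JTX1,JTX2}, such as the insertion of isolated singularities or of holes.

\begin{Theorem}\label{thm:stable}
Let $n\ge3$, let $f$ satisfy \eqref{eq:nondeg}, and let $\nu\ge0$ be a measure with $M:=|\nu-f\ud x|(\R^n)<\infty$. For each $\varphi\in\Sol(f)$ there is exactly one $u\in\Sol(\nu)$ such that $u-\varphi$ is bounded and $u(0)=\varphi(0)$. It satisfies
\[
\|u-\varphi\|_{L^\infty(\R^n)}\le C(n,\lambda,\Lambda)M^{2/n},
\]
and $\varphi\mapsto u$ is a homeomorphism of $\Sol(f)$ onto $\Sol(\nu)$.
\end{Theorem}

For $f\equiv1$, a more precise statement, with the sharp constant, is proved in \cite{JTX2}. We do not determine the best value of $D$, or the topology of $\Sol(\nu)$ beyond its dimension.

\subsection{Ideas of the proof}

There is no model solution to compare with, so we compare solutions with each other. As in \cite[Section 4]{JTX1}, their difference is followed across a geometric sequence of sections. The linear dimension count of \cite{CM} is not available, because the equation for a difference depends on the pair, and because the sections of two solutions may drift apart in shape. We count in the sense of metric entropy instead.

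The analytic input is Proposition \ref{prop:equi}: if two solutions are $\eps$-close in a normalized section, then their difference divided by $\eps$ is equicontinuous down to any fixed scale. Since $\nu$ may be arbitrary at small scales, the Harnack inequalities of Caffarelli-Guti\'errez \cite{CG} and Maldonado \cite{Mal} do not apply. For periodic measures a substitute was found in \cite{JLTT}. We use an argument at a single scale. It combines a contact set estimate as in \cite{CG}, the logarithmic estimate of Moser \cite{Mo}, and a Poincar\'e inequality of Brascamp-Lieb type \cite{BL} in the Legendre variables.

It follows that a family of nearby solutions splits into a bounded number of families which are twice as close one scale further down. At height $4^J$, the possible shapes of a section account for only exponentially many families. Descending $J$ scales, we obtain $C^J$ families of diameter $2^{-J}$, which is a dimension bound. Iterated coverings of this kind are familiar from the theory of attractors \cite{MP,Ma}.

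The lower bound comes from a degree argument for Dirichlet problems on large ellipsoids. The idea of controlling the shape of a fixed sublevel set by varying a large domain goes back to \cite{CW}. The examples in Theorem \ref{thm:sharp} are radial functions that are almost conical on long ranges of scales, where many solutions of the linearized equation grow more slowly than $|x|^2$.

\medskip

Section \ref{sec:notation} fixes notation. Section \ref{sec:sections} describes the large sections of a solution, and Section \ref{sec:osc} proves the oscillation estimates. Theorem \ref{thm:main} and Corollary \ref{cor:moments} are proved in Section \ref{sec:dim}, Theorem \ref{thm:sharp} in Section \ref{sec:sharp}, and Theorem \ref{thm:stable} in Section \ref{sec:stable}.

\section{Notation and Conventions}\label{sec:notation}

Except in Section \ref{sec:sharp}, $\nu$ satisfies (D) and $\Sol=\Sol(\nu)$. Constants depending only on $n$ and $b$ are called universal and are denoted by $c$ and $C$. We write $\rho(S)$ for the inradius of a convex set $S$, and we fix a radius
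\[
r_1\ge\max\{1,nr_0\}\quad\text{with}\quad\nu(B_{r_1})>0 .
\]

Let $\M u=\nu$ in an open convex set $\Omega$. For $p\in\partial u(y)$ put $\ell_{y,p}(x)=u(y)+p\cdot(x-y)$ and
\[
S_h=S_h(y,p)=\{x\in\Omega:\ u(x)<\ell_{y,p}(x)+h\}.
\]
This section is \emph{complete} if it is bounded and $u-\ell_{y,p}$ extends continuously to its boundary with the value $h$. It is \emph{thick} if it is complete and $\rho(S_h)\ge nr_0$.

\subsection{Standard facts}

The following can be found in \cite[Chapter 2]{F}.
\begin{itemize}
\item[(F1)] A locally bounded sequence of convex functions has a locally uniformly convergent subsequence, along which the Monge-Amp\`ere measures converge weakly.
\item[(F2)] If $w\in C(\overline S)$ is convex and vanishes on $\partial S$, then
\[
|w(x)|^n\le C(n)\operatorname{diam}(S)^{n-1}\dist(x,\partial S)\,\M w(S).
\]
\item[(F3)] In a bounded convex domain the comparison principle holds, and the Dirichlet problem with a finite measure and affine boundary data has a unique convex solution. In a ball, the boundary data may be any continuous function.
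\end{itemize}
If $\ell$ is affine and $\tilde u(x)=h^{-1}(u-\ell)(y+Tx)$, then
\begin{equation}\label{eq:affine}
\M\tilde u(G)=h^{-n}|\det T|\,\M u(y+TG).
\end{equation}

\subsection{Reduction to smooth solutions}\label{sec:smooth}

Let $u$ be convex in $\R^n$, let $R>0$, and let $\eta_k$ be standard mollifiers. Solve
\[
\det D^2u_k=(\M u)*\eta_k+1/k\ \text{ in }B_R,\qquad u_k=u*\eta_k\ \text{ on }\partial B_R .
\]
By \cite{CNS}, $u_k\in C^\infty(\overline{B_R})$ and $D^2u_k>0$. If $g_k$ is the convex envelope of the boundary data, then (F2) and (F3) give $g_k-C_u\dist(\cdot,\partial B_R)^{1/n}\le u_k\le g_k$. Hence $u_k\to u$ uniformly in $\overline{B_R}$, by (F1) and uniqueness. If $\M u=\M v$, the approximations of $u$ and $v$ again have the same Monge-Amp\`ere measure.

\section{The geometry of large sections}\label{sec:sections}

For $r_0=0$ the results of this section are essentially those of \cite{C91,GH}. We give the proofs in order to keep track of the scale $r_0$.

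\begin{Lemma}\label{lem:basic}
If $S_h=S_h(y,p)$ is complete, then $h^n\le C\nu(S_h)|S_h|$. If it is thick, then also $\nu(S_h)|S_h|\le Ch^n$, there is an invertible matrix $T$ with
\begin{equation}\label{eq:T}
B_c\subset T^{-1}(S_h-y)\subset B_1,
\end{equation}
and
\begin{equation}\label{eq:half}
(1+c)(S_{h/2}-y)\subset S_h-y .
\end{equation}
Consequently, there is a universal $\alpha\in(0,1)$ such that if $S_h$ is thick, $t\ge1$, and $S_{th}$ is complete, then
\begin{equation}\label{eq:growth}
c\,t^\alpha(S_h-y)\subset S_{th}-y\subset t(S_h-y).
\end{equation}
\end{Lemma}

\begin{proof}
By John's lemma, $E\subset S_h\subset nE$ for an ellipsoid $E$. In view of \eqref{eq:affine}, we may compute in coordinates where $E=B_1$, $h=1$ and $\ell_{y,p}=0$. Then (F2) at $y$ gives $\M u(S_1)\ge c$. Subgradients at points of $B_{1/2}$ have length at most $2$, so $\M u(B_{1/2})\le C$.

If the section is thick, then in the original coordinates $E$ contains a ball of radius $r_0$. Applying (D) to $E,2E,4E,\dots$ gives $\M u(S_1)\le C$. Now (F2) shows that $B_c(x)\subset S_1$ for every $x\in S_{1/2}$. Since $|x-y|\le2n$ for $x\in S_1$, we obtain \eqref{eq:T} and \eqref{eq:half}. The first inclusion in \eqref{eq:growth} follows by iterating \eqref{eq:half}, and the second from convexity.
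\end{proof}

In particular, a complete section of height at most $h$ that contains $B_{r_1}$ has volume at most $Ch^n/\nu(B_{r_1})$. By convexity,
\begin{equation}\label{eq:bounded}
\text{such a section lies in a ball $B_R$ with $R$ depending only on $h$ and $\nu$.}
\end{equation}

\begin{Lemma}\label{lem:compact}
Every section of every $u\in\Sol$ is bounded. For each $m$, the functions in
\[
\K_m=\{u\in\Sol:\ |u|\le m\text{ in }B_{r_1}\}
\]
satisfy $|u(x)|\le C_m(1+|x|)^{1/\alpha}$, and $\K_m$ is compact. Hence $\Sol$ is locally compact, and its topology is that of the norm $\|\cdot\|_*$.
\end{Lemma}

\begin{proof}
Let $p\in\partial u(y)$. Subtracting $\ell_{y,p}$, we may assume that $u\ge0$ and $p=0$. Since $\nu\ne0$, the convex hull of $\partial u(\R^n)$ has an interior point $p_0$, and $u-p_0\cdot x$ is coercive. For $0<s\le1$ the functions
\[
u_s=u-sp_0\cdot x=(1-s)u+s(u-p_0\cdot x)
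\]
are coercive and uniformly bounded below. For large $h$, the sets $\{u_s<h\}$ are complete sections of $u$ which contain $B_{r_1}$ and have bounded heights. By \eqref{eq:bounded} they are uniformly bounded. Letting $s\to0$, we see that $\{u<h\}$ is bounded.

If $u\in\K_m$ and $p\in\partial u(0)$, then $|p|\le2m$, and $S_h(0,p)\supset B_{r_1}$ for some $h$ depending only on $m$ and $r_1$. The growth bound follows from \eqref{eq:growth} and $u\ge\ell_{0,p}$. With (F1), it shows that $\K_m$ is compact and that the two topologies agree on $\K_m$. In both topologies, the interiors of the sets $\K_m$ cover $\Sol$.
\end{proof}

Let $u\in\Sol$, let $S_h(y,p)$ be thick, and let $T$ be as in \eqref{eq:T}. We call
\[
\tilde u(x)=h^{-1}(u-\ell_{y,p})(y+Tx)
\]
the \emph{normalization} of $u$ in this section. We denote its sections by $\tilde S_\tau(z,q)$, and put $\tilde S_\tau=\{\tilde u<\tau\}$. By Lemma \ref{lem:basic}, $B_c\subset\tilde S_1\subset B_1$ and $\M\tilde u(B_1)\ge c$.

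\begin{Lemma}\label{lem:normal}
There are universal constants $C_0,C_1\ge n$ and $A\ge1$ for which the following hold, after decreasing $\alpha$ if necessary. Let $z\in\tilde S_1$, $q\in\partial\tilde u(z)$ and $0<\tau\le1$.
\begin{itemize}
\item[(i)] We have $B_c(z)\subset\tilde S_2$ and $B_{c\tau}(z)\subset\tilde S_\tau(z,q)$. The section of $u$ corresponding to $\tilde S_\tau(z,q)$ has inradius at least $c\tau\rho(S_h)$.
\item[(ii)] If $\tau\rho(S_h)\ge C_0r_0$, then $\tilde S_\tau(z,q)\subset B_{C\tau^\alpha}(z)$.
\item[(iii)] If $\rho(S_h)\ge C_1r_0$, then
\begin{equation}\label{eq:twosided}
A^{-1}|x|^{1+\alpha}-A\le\tilde u(x)\le A(1+|x|)^{1/\alpha}\quad\text{in }\R^n .
\end{equation}
\end{itemize}
\end{Lemma}

\begin{proof}
(i) By \eqref{eq:half}, $\tilde S_2\supset(1+c)\tilde S_1\supset\tilde S_1+B_{c'}$. Thus $0\le\tilde u\le2$ in $B_{c'}(z)$ and $|q|\le C$, and the second inclusion follows from convexity. The last assertion holds because $TB_1\supset S_h-y$.

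(ii) The bound $|q|\le C$ gives $\tilde S_1\subset\tilde S_{C'}(z,q)$ with $C'$ universal. This engulfing property is affine invariant and holds for every thick section. The section $\tilde S_{C'}(z,q)$ corresponds to a thick section and contains $0$. Exchanging the roles of $0$ and $z$, we get $\tilde S_{C'}(z,q)\subset\tilde S_{C'^2}\subset B_{C'^2}$. If $C_0$ is large, then by (i) the section $\tilde S_\tau(z,q)$ also corresponds to a thick section. Now apply \eqref{eq:growth} at $z$ with $t=C'/\tau$.

(iii) The upper bound is \eqref{eq:growth}. For the lower bound, let $x\in\partial\tilde S_1$ and $z=x/2$, so that $|z|\ge c$. By (ii), if $C_1$ is large there is a universal $\tau\in(0,1)$ with $0\notin\tilde S_\tau(z,q)$. If $\ell$ is the support function of $\tilde u$ at $z$ with slope $q$, then
\[
1-2\tilde u(x/2)=(\tilde u-\ell)(0)+(\tilde u-\ell)(x)\ge\tau .
\]
Thus $\tilde S_1\subset2\tilde S_\vartheta$ with $\vartheta=(1-\tau)/2<1/2$. The same argument applies to all higher sections at $y$, so $\tilde S_{\vartheta^{-k}}\subset B_{2^k}$ for every $k\ge0$. This gives the lower bound.
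\end{proof}

\section{Oscillation estimates for the difference of two solutions}\label{sec:osc}

For a smooth convex function $u$ with $D^2u>0$, let $(U^{ij})=U$ be the cofactor matrix of $D^2u$. It is divergence free. We begin with a measure estimate that uses only the growth of $u$.

\begin{Lemma}\label{lem:measure}
Given $A\ge1$ and $\alpha\in(0,1)$, there are $R>1$ and $C$, depending only on $n$, $A$ and $\alpha$, with the following property. Suppose that $u\in C^\infty(\overline{B_R})$ satisfies $D^2u>0$ and the bounds \eqref{eq:twosided} in $\overline{B_R}$. If $w\in C^\infty(\overline{B_R})$ is positive and $U^{ij}w_{ij}\le0$, then
\[
\M u\Big(\big\{x\in B_1:\ w(x)>e^{C+t}\inf_{B_1}w\big\}\Big)\le \frac{C}{t^2}\qquad\text{for all }t>0 .
\]
\end{Lemma}

\begin{proof}
In this proof the constants depend only on $n$, $A$ and $\alpha$. We may assume $\inf_{B_1}w=1$. Put $g=\log w$.

\textbf{Step 1. A contact set.} For $|p|<1$, the minimum of $u+w-p\cdot x$ over $\overline{B_1}$ is at most $C$. By \eqref{eq:twosided} we can fix $R_1>1$ such that this function is larger on $\partial B_{R_1}$. Its minimum over $\overline{B_{R_1}}$ is then attained in
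\[
\Gamma=\{x\in B_{R_1}:\ D^2(u+w)(x)\ge0,\ g(x)\le C\},
\]
so $\nabla(u+w)(\Gamma)\supset B_1$. Since $\tr\big((D^2u)^{-1}D^2(u+w)\big)\le n$, the arithmetic-geometric mean inequality gives $\det D^2(u+w)\le\det D^2u$ on $\Gamma$. By the area formula,
\begin{equation}\label{eq:contact}
\M u(\Gamma)\ge|B_1| .
\end{equation}

\textbf{Step 2. The logarithmic estimate.} The bounds \eqref{eq:twosided} in $B_{2R_1}$ give a ball $P=B_\sigma$ containing $\nabla u(B_{R_1})$. They also give $R_2\ge R_1$ such that $\overline P\subset\nabla u(B_{R_2})$. Set $R=3R_2$. We have $U^{ij}g_{ij}+U^{ij}g_ig_j\le0$. Test this with $\zeta^2$, where $\zeta\in C_c^\infty(B_{2R_2})$ equals $1$ in $B_{R_2}$. This gives
\begin{equation}\label{eq:log}
\int_{B_{R_2}}U^{ij}g_ig_j\le4\int U^{ij}\zeta_i\zeta_j\le C\int_{B_{2R_2}}\det(D^2u+I)\le C .
\end{equation}
The last integral is the volume of the image of $B_{2R_2}$ under $x\mapsto\nabla u(x)+x$, and this image is bounded.

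\textbf{Step 3. A Poincar\'e inequality.} Let $\psi$ be the Legendre transform of $u$. It is smooth in $P$, with $|\nabla\psi|\le R_2$. Put $G=g\circ\nabla\psi$ and $e=(D^2\psi)^{-1}\nabla G\cdot\nabla G$. The change of variables $p=\nabla u(x)$ and \eqref{eq:log} give $\int_Pe\ud p\le C$. For $p,p'\in P$ and $p_s=(1-s)p+sp'$, the Cauchy-Schwarz inequality gives
\[
|G(p')-G(p)|^2\le\Big[\big(\nabla\psi(p')-\nabla\psi(p)\big)\cdot(p'-p)\Big]\int_0^1e(p_s)\ud s\le C\int_0^1e(p_s)\ud s .
\]
Integrate over $P\times P$. Use $p_s$ as a new variable in place of $p$ if $s\le1/2$, and in place of $p'$ otherwise. The Jacobian factor is at most $2^n$, so
\[
\int_{B_{R_1}}\int_{B_{R_1}}|g(x)-g(x')|^2\ud\M u(x)\ud\M u(x')\le\int_P\int_P|G(p)-G(p')|^2\ud p\ud p'\le C .
\]
Restrict to $x'\in\Gamma$ and to those $x\in B_1$ with $g(x)>C+t$, and use \eqref{eq:contact}.
\end{proof}

\begin{Lemma}\label{lem:osc}
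There are universal $K>1$ and $\theta\in(0,1)$ with the following property. Let $u,v\in\Sol$, and let $S_h=S_h(y,p)$ be a section of $u$ with $\rho(S_h)\ge C_1r_0$. If $|u-v|\le h$ in $S_{Kh}$, then
\[
\osc_{S_h}(u-v)\le\theta\osc_{S_{Kh}}(u-v).
\]
In particular, if $u,v\in\Sol$ and $u-v$ is bounded, then $u-v$ is constant.
\end{Lemma}

\begin{proof}
Normalize $u$ in $S_h$, apply the same transformation to $v$, and keep the names $u$ and $v$. Let $R$ be given by Lemma \ref{lem:measure} with $A+2$ in place of $A$. By \eqref{eq:twosided}, $\overline{B_R}\subset\tilde S_K$ for a universal $K$. Then $|u-v|\le1$ in $\overline{B_R}$, and it suffices to prove
\[
\osc_{B_1}(u-v)\le\theta\osc_{B_R}(u-v).
\]
By Section \ref{sec:smooth}, we may assume that $u$ and $v$ are smooth in $\overline{B_R}$, have the same Hessian determinant, satisfy \eqref{eq:twosided} there with $A+2$, and that $\M u(B_1)\ge c$.

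The arithmetic-geometric mean inequality gives $U^{ij}v_{ij}\ge n\det D^2u$, that is, $U^{ij}(u-v)_{ij}\le0$. The same holds with $u$ and $v$ exchanged. For $\eps>0$ put
\[
w_1=u-v-\inf_{B_R}(u-v)+\eps,\qquad w_2=\sup_{B_R}(u-v)-(u-v)+\eps .
\]
Apply Lemma \ref{lem:measure} to $(u,w_1)$ and to $(v,w_2)$. Choose $t$ universal and so large that each exceptional set has less than half of the mass $\M u(B_1)=\M v(B_1)$. At some point of $B_1$ we then have $w_i\le C\inf_{B_1}w_i$ for both $i$. Adding these inequalities and letting $\eps\to0$ gives
\[
\osc_{B_R}(u-v)\le C\Big(\osc_{B_R}(u-v)-\osc_{B_1}(u-v)\Big),
\]
as required. For the last assertion, let $h\to\infty$ in the estimate just proved.
\end{proof}

\begin{Proposition}\label{prop:equi}
For every $\delta\in(0,1)$ there are $\sigma,\eps_0\in(0,1)$ and $L\ge n$, depending only on $n$, $b$ and $\delta$, with the following property. Let $u,v\in\Sol$, and let $S_h=S_h(y,p)$ be a section of $u$ with $\rho(S_h)\ge Lr_0$. If $|u-v|\le\eps h$ in $S_{2h}$ with $\eps\le\eps_0$, then
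\[
\osc_{x+TB_\sigma}(u-v)\le\delta\eps h\qquad\text{for every }x\in S_h,
\]
where $T$ is as in \eqref{eq:T}.
\end{Proposition}

\begin{proof}
Normalize in $S_h$, and let $z\in\tilde S_1$ and $q\in\partial\tilde u(z)$. By Lemma \ref{lem:normal}(i) and (ii), if $L$ is large there is a universal $\tau_0$ with $\tilde S_{\tau_0}(z,q)\subset\tilde S_2$. Choose $k$ with $2\theta^k\le\delta$, and put $\eps_0=K^{-k}\tau_0$. Increase $L$ so that the section of $u$ corresponding to $\tilde S_{\eps_0}(z,q)$ has inradius at least $C_1r_0$.

Lemma \ref{lem:osc} now applies at each of the heights $K^j\eps_0$, $0\le j<k$. Thus the oscillation of the normalized difference over $\tilde S_{\eps_0}(z,q)$ is at most $2\theta^k\eps\le\delta\eps$. By Lemma \ref{lem:normal}(i), this section contains $B_\sigma(z)$ with $\sigma=c\eps_0$.
\end{proof}

\section{The dimension of the space of solutions}\label{sec:dim}

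\subsection{The upper bound}

Fix $m$ and let
\[
\K^0=\{u\in\K_m:\ u\ge u(0)=0\}.
\]
Constants written $C_m$ may depend on $m$ and $\nu$. Let $\sigma$, $\eps_0$ and $L$ be given by Proposition \ref{prop:equi} with $\delta=1/32$. By Lemma \ref{lem:compact} and \eqref{eq:bounded}, there is $h_0\ge1$ such that
\begin{equation}\label{eq:h0}
B_{r_1+Lr_0}\subset\{u<h_0\}\subset B_{C_m}\qquad\text{for all }u\in\K^0 .
\end{equation}
Fix an integer $J\ge1$, and put
\[
h_j=4^jh_0,\qquad e_j=2^{j-J}\eps_0/4\qquad(0\le j\le J).
\]
We call $\mathcal C\subset\K^0$ a \emph{$j$-cluster} if
\[
|u-v|\le e_jh_j\ \text{ in }\{u<h_j\}\qquad\text{for all }u,v\in\mathcal C .
\]

\begin{Lemma}\label{lem:top}
The set $\K^0$ is a union of at most $C_m4^{n^2J}$ $J$-clusters.
\end{Lemma}

\begin{proof}
For $u\in\K^0$, let $T_u$ satisfy \eqref{eq:T} for the section $\{u<h_J\}$. By \eqref{eq:h0} and \eqref{eq:growth}, $\|T_u^{-1}\|\le1$ and $\|T_u\|\le C_m4^J$. Hence there are at most $C_m4^{n^2J}$ matrices $T$ such that every $T_u$ is within distance $1/2$ of one of them.

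If $\|T-T_u\|\le1/2$, then $\|T_u^{-1}T-I\|\le1/2$. Therefore $\{u<h_J\}\subset TB_2$, and $0\le u(Tx)/h_J\le C$ in $B_3$ by \eqref{eq:growth}. The convex functions with this bound form a totally bounded subset of $C(\overline{B_2})$. So the solutions associated with a given $T$ split into a universal number of classes, in each of which the functions $u(Tx)/h_J$ differ by at most $e_J=\eps_0/4$ in $B_2$. Each class is a $J$-cluster.
\end{proof}

\begin{Lemma}\label{lem:split}
There is a universal $N$ such that, for $1\le j\le J$, every $j$-cluster is a union of at most $N$ $(j-1)$-clusters.
\end{Lemma}

\begin{proof}
Let $\mathcal C$ be a $j$-cluster. Fix $u\in\mathcal C$ and put $S=\{u<h_j/2\}$. Every $v\in\mathcal C$ satisfies $v\ge h_j/4$ on $\partial S$. The convex set $\{v<h_{j-1}\}$ contains $0$ and does not meet $\partial S$, so it lies in $S$.

Apply Proposition \ref{prop:equi} in $S$, with $h=h_j/2$ and $\eps=2e_j\le\eps_0$. It gives a cover of $S$ by a universal number $k$ of sets $x_i+TB_\sigma$, with $x_i\in S$, on each of which
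\[
\osc(v-u)\le e_jh_j/32\qquad\text{for every }v\in\mathcal C .
\]
Divide $[-e_jh_j,e_jh_j]$ into $64$ equal intervals. Sort the functions $v\in\mathcal C$ according to the intervals containing the $k$ numbers $(v-u)(x_i)$. This gives at most $N=64^k$ classes. If $v$ and $v'$ lie in the same class, then
\[
|v-v'|\le\tfrac{3}{32}e_jh_j\le e_{j-1}h_{j-1}\quad\text{in }S\supset\{v<h_{j-1}\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}. The upper bound]
By Lemmas \ref{lem:top} and \ref{lem:split}, $\K^0$ is a union of at most $C_m(4^{n^2}N)^J$ sets, each of which is a $j$-cluster for every $0\le j\le J$. Let $u$ and $v$ lie in one of these sets, and let $x\in\R^n$.

If $u(x)<h_J$, let $j$ be the least index with $u(x)<h_j$. Then $h_j\le h_0+4u(x)$, and
\[
|u(x)-v(x)|\le2^{j-J}h_j\le2^{-J}\big(h_0+4u(x)\big)^{3/2}.
\]
If $u(x)\ge h_J$, then $u(x)^{1/2}\ge2^J$, and
\[
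|u(x)-v(x)|\le2^{-J}u(x)^{1/2}\big(u(x)+v(x)\big).
\]
The growth bound of Lemma \ref{lem:compact} now gives $\|u-v\|_*\le C_m2^{-J}$. As $J$ is arbitrary, $\K^0$ is covered by $C_m\eps^{-D_0}$ balls of radius $\eps$, where $D_0=\lceil\log_2(4^{n^2}N)\rceil$.

Subtracting a support function at $0$ maps $\K_m$ into a set of the form $\K^0$, with a larger $m$, and the subtracted affine functions have bounded coefficients. Hence $\K_m$ is covered by $C_m\eps^{-D}$ balls of radius $\eps$, with $D=D_0+n+1$. Every compact subset of $\Sol$ lies in some $\K_m$, so this proves the covering assertion.

Topological dimension is at most Hausdorff dimension, and does not increase under countable unions of closed sets \cite[Chapters VII and III]{HW}. Therefore $\dim\Sol\le D$. Local compactness and polynomial growth were proved in Lemma \ref{lem:compact}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
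We use a random projection, as in the embedding theorems of \cite{Ma,HK}. Choose a sequence $\eta_j\in C_c(\R^n)$, $j\ge1$, with $\int|\eta_j|e^{|x|}\le1$, such that no nonzero continuous function is orthogonal to all the $\eta_j$. Put $\chi_i=\sum_j2^{-j}\gamma_{ij}\eta_j$, where the $\gamma_{ij}$ are independent and uniformly distributed in $[-1,1]$. Then $|\int w\chi_i|\le\|w\|_*$.

The set
\[
W_{m,j}=\Big\{u-v:\ u,v\in\K_m,\ \Big|\int(u-v)\eta_j\Big|\ge1/m\Big\}
\]
is covered by $C_m\eps^{-2D}$ balls of radius $\eps$ centered in $W_{m,j}$. For each center $w$, the probability that $|\int w\chi_i|\le\eps$ for all $i\le2D+1$ is at most $(2^jm\eps)^{2D+1}$. Letting $\eps\to0$, we find that almost surely no element of $W_{m,j}$ is orthogonal to all the $\chi_i$. The countably many sets $W_{m,j}$ contain every nonzero difference of two solutions.
\end{proof}

\subsection{The lower bound}

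Let $\Xi=\R\times\R^n\times\mathrm{Sym}_0$, where $\mathrm{Sym}_0$ is the space of traceless symmetric matrices. Its dimension is $n(n+3)/2$. For a bounded open convex set $Z$, let $\mathbf c(Z)$ be its centroid, and let $\mathbf m(Z)$ be the traceless part of the logarithm of its covariance matrix. Recall that $Z$ lies between two dilates of its ellipsoid of inertia, with factors depending only on $n$. Thus a bound on $\mathbf m(Z)$ makes $Z$ comparable to a ball centered at $\mathbf c(Z)$.

Fix $h>0$. Let $u$ be a coercive convex function on $\Omega=\R^n$, or a convex function on an ellipsoid $\Omega$ that is constant on $\partial\Omega$. We set
\[
Z(u)=\{x\in\Omega:\ u(x)<\min u+h\},\qquad F(u)=\big(\min u,\ \mathbf c(Z(u)),\ \mathbf m(Z(u))\big)\in\Xi .
\]

\begin{Proposition}\label{prop:degree}
For every $\beta\ge1$ there is $h_\beta$ such that the following holds for $h\ge h_\beta$. For every continuous map $\Psi:C(\R^n)\to\Xi$ with $|\Psi|\le\beta$, there is a coercive $u\in\Sol$ with $F(u)=\Psi(u)$.
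\end{Proposition}

\begin{proof}
For $s>0$ and $\xi=(a,x_0,M)\in\Xi$, let $E=x_0+se^{M/2}B_1$, so that $\mathbf c(E)=x_0$ and $\mathbf m(E)=M$. Let $u_{s,\xi}$ solve $\M u=\nu$ in $E$ with $u=a$ on $\partial E$. We regard it as an element of $C(\R^n)$ by extending it by $a$. By (F1)--(F3) it depends continuously on $(s,\xi)$. The indicator function of $Z(u_{s,\xi})$ then varies continuously in $L^1$, so $F(u_{s,\xi})$ is continuous as well.

\textbf{Step 1. A priori bounds.} Suppose that $u=u_{s,\xi}$ satisfies $|F(u)|\le\beta$. Write $Z=Z(u)$ and $H=a-\min u$. Since $Z$ is comparable to a ball with bounded center, there is $R_\beta$ such that
\[
\text{either}\quad Z\supset B_{r_1}\quad\text{or}\quad Z\subset B_{R_\beta}.
\]

If $H\le h$, then $Z=E$ and $|\xi|\le2\beta+h$. In this case $s$ is bounded too, by the alternative above and \eqref{eq:bounded}.

If $H>h$, then $Z$ is a complete section of height $h$, so $h^n\le C\nu(Z)|Z|$. We choose $h_\beta$ so large that this excludes $Z\subset B_{R_\beta}$. Then \eqref{eq:bounded} gives
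\begin{equation}\label{eq:Z}
B_{r_1}\subset Z\subset B_{C_*},
\end{equation}
where $C_*$ and $c_*$ denote constants depending only on $\nu$, $\beta$ and $h$. Let $y$ be a minimum point of $u$. By \eqref{eq:T} and \eqref{eq:growth},
\begin{equation}\label{eq:E}
B_{c_*H^\alpha}(y)\subset E\subset B_{C_*H}(y),\qquad |u(x)|\le C_*(1+|x|)^{1/\alpha}\ \text{ in }E .
\end{equation}
Since $|E|=s^n|B_1|$, an upper bound on $s$ bounds $H$, and hence bounds $\xi$. Also $H\to\infty$ as $s\to\infty$, so that $E$ exhausts $\R^n$.

\textbf{Step 2. The degree.} Fix $\bar s>0$. By Step 1 there is $\bar L>\beta+1$ such that
\[
\Phi_s(\xi)=F(u_{s,\xi})-\Psi(u_{s,\xi})
\]
does not vanish for $|\xi|=\bar L$ and $0<s\le\bar s$. For small $s$ and $|\xi|\le\bar L$, (F2) gives $H\le\min\{h,1\}$. Then $Z=E$, and $|\Phi_s(\xi)-\xi|\le1+\beta<\bar L$. So $\Phi_s$ has degree one in the ball of radius $\bar L$. By homotopy invariance, $\Phi_{\bar s}$ has a zero $\xi_{\bar s}$.

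\textbf{Step 3. Passing to the limit.} Let $\bar s\to\infty$. By \eqref{eq:E} and (F1), a subsequence of $u_{\bar s,\xi_{\bar s}}$ converges locally uniformly to some $u\in\Sol$. By \eqref{eq:Z}, $u$ is coercive and $F$ passes to the limit. Thus $F(u)=\Psi(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}. The lower bound]
Take $\beta=1$ and $h=h_1$ in Proposition \ref{prop:degree}, and let $X$ be the set of coercive $u\in\Sol$ with $|F(u)|\le1$. The proof of \eqref{eq:Z} applies to these functions. Hence $X$ is a closed subset of $\K_{1+h}$, so it is compact, and $F$ is continuous on it.

Suppose that $\dim X<\dim\Xi$. By \cite[Theorem VI 1]{HW}, a continuous map from such a space into a cube of $\Xi$ can be uniformly approximated by continuous maps omitting any given point. So there is a continuous $G:X\to\Xi\setminus\{0\}$ with $|F-G|\le1$. By Tietze's theorem, $F-G$ extends to a continuous map $\Psi$ from $C(\R^n)$ to the closed unit ball of $\Xi$. The solution $u$ given by Proposition \ref{prop:degree} then lies in $X$ and satisfies $G(u)=0$, a contradiction. Hence $\dim\Sol\ge\dim X\ge n(n+3)/2$.
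\end{proof}

\section{Sharpness}\label{sec:sharp}

In this section $r=|x|$ and $t=\log r$. We construct a radial function $\varphi$ whose linearized equation has many slowly growing solutions, and then correct these to solutions of $\det D^2u=\det D^2\varphi$.

\subsection{The radial solution}

Let $\eps_1\ge\eps_2\ge\cdots$ be numbers in $(0,1/2]$, and put $\eps_0=1$. Divide $[0,\infty)$ into consecutive intervals $I_i=[a_i,a_{i+1})$, $i\ge1$, of lengths $15n/\eps_i$, and set $\eps(t)=\eps_i$ on $I_i$. Choose a smooth function $q$ on $\R$, equal to $1$ for $t\le0$, such that
\[
q\ge\eps_i\ \text{ on }I_i,\qquad q=\eps_i\ \text{ on }[a_i+1,a_{i+1}],\qquad\int_{I_i}(q-1)\ud t=0 .
\]
We take the profile of $q$ on $I_i$ to depend only on $n$, $\eps_{i-1}$ and $\eps_i$. Define
\[
\varphi(0)=0,\qquad\varphi'(r)=r\exp\int_{-\infty}^{t}(q-1)\ud s,\qquad f=\det D^2\varphi .
\]
Then $\varphi=|x|^2/2$ in $B_1$, $r\varphi''=q\varphi'$, and $f=q\,(\varphi'/r)^n$ is smooth and positive.

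We write $\kappa(t)$ for any quantity that is bounded for $t\le0$ and, on $I_i$, is bounded in terms of $n$, $\eps_{i-1}$, $\eps_i$ and $\eps_{i+1}$. Examples are $f^{\pm1}$, $|(D^2\varphi)^{\pm1}|$, the scale invariant H\"older norms of $D^2\varphi$, and the resulting constants in interior elliptic estimates on dyadic annuli. Only finitely many such quantities occur below.

For part (i) of Theorem \ref{thm:sharp}, all the $\eps_i$ with $i\ge1$ equal one small number, so each $\kappa$ is bounded. For part (ii), the $\eps_i$ take the values $2^{-1},2^{-2},\dots$ in turn. Each value is repeated so many times that $\omega(r)^{-1}\le f\le\omega(r)$ for large $r$, and that
\begin{equation}\label{eq:kappa}
\kappa(t)\le Ce^{t/100}\qquad\text{for }t\ge0 .
\end{equation}
Thus \eqref{eq:kappa} holds in both cases. In this section $C$ may depend on the whole construction.

\subsection{The linearized equation}

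The linearized operator at $\varphi$ is
\[
L_\varphi z=\frac{f}{r^2\varphi''}\,\mathcal Lz,\qquad\mathcal L=\partial_t^2+\big((n-1)q-1\big)\partial_t+q\,\Delta_{\mathbb S^{n-1}} .
\]
Let $\mu_k=k(k+n-2)$. Let $g_k$ be the function, equal to $e^{kt}$ for $t\le0$, for which $\mathcal L(g_kY)=0$ whenever $Y$ is a spherical harmonic of degree $k$. Put
\[
t_k=\inf\big\{t\ge0:\ \eps(t)\big(\mu_k-\tfrac32(n-1)\big)\le\tfrac34\big\}\in[0,\infty].
\]
Note that $t_0=t_1=0$, and that every finite $t_k$ is one of the $a_i$.

\begin{Lemma}\label{lem:modes}
Each $g_k$ is positive and nondecreasing. Uniformly in $k$,
\begin{align}
g_k(t)&\le e^{-\frac32(s-t)}g_k(s)&&\text{if }t\le s\le t_k\text{ and }k\ge2,\label{eq:fast}\\
g_k(t)&\le\kappa(t)e^{\frac85(t-s)}g_k(s)&&\text{if }t_k\le s\le t.\label{eq:slow}
\end{align}
\end{Lemma}

\begin{proof}
We have $g_0=1$ and $g_1=e^t$, so let $k\ge2$. The function $y=g_k'/g_k$ equals $k$ for $t\le0$ and satisfies
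\[
y'=y-y^2+q\big(\mu_k-(n-1)y\big).
\]
The interval $[1,\mu_k/(n-1)]$ contains $k$ and is invariant for this equation. For $0\le t<t_k$, the right-hand side is positive at $y=3/2$, because $q\ge\eps(t)$. So $y\ge3/2$ up to time $t_k$, which is \eqref{eq:fast}.

Now let $a_i\ge t_k$. Then $y\le\mu_k\le n/\eps_i$. At the points of $[a_i+1,a_{i+1}]$ where $y\ge3/2$,
\[
y'\le y-y^2+\tfrac34\le-2\big(y-\tfrac32\big).
\]
Hence
\[
\int_{I_i}\big(y-\tfrac32\big)_+\ud t\le\frac{3n}{2\eps_i}=\frac{|I_i|}{10}.
\]
An interval $[s,t]$ consists of whole intervals $I_i$ and at most two partial ones. Thus $\int_s^ty\le\frac85(t-s)+3n/\eps(t)$, which is \eqref{eq:slow}.
\end{proof}

For $j\in\{0,2\}$ and $\gamma\in\R$, define
\[
\|z\|_{j,\gamma}=\|z\|_{C^{j,1/2}(B_2)}+\sup_{R\ge1}R^{-\gamma}\|z(R\,\cdot)\|_{C^{j,1/2}(B_2\setminus B_1)} .
\]
Let $\mathcal X$ and $\mathcal Y$ be the Banach spaces with norms $\|\cdot\|_{2,\,5/3}$ and $\|\cdot\|_{0,\,-5/8}$, respectively.

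\begin{Lemma}\label{lem:inverse}
There is a bounded linear operator $\mathcal G:\mathcal Y\to\mathcal X$ with $L_\varphi\mathcal GG=G$.
\end{Lemma}

\begin{proof}
Let $G$ have norm at most one in $\mathcal Y$. We must solve $\mathcal Lz=\Theta$, where $\Theta=r^2\varphi''G/f$. By \eqref{eq:kappa}, $|\Theta|\le Ce^{7t/5}$ for all $t\in\R$. Let $\Theta_k(t)$ be the component of $\Theta(t,\cdot)$ in the spherical harmonics of degree $k$. Let $\pi>0$ satisfy $\pi'/\pi=(n-1)q-1$, and put
\[
\Psi_k(s)=\int_{-\infty}^s\frac{\pi(\tau)g_k(\tau)}{\pi(s)g_k(s)}\,\Theta_k(\tau)\ud\tau,\qquad z_k(t)=\int_{t_k}^t\frac{g_k(t)}{g_k(s)}\,\Psi_k(s)\ud s .
\]
By variation of constants, $\mathcal Lz_k=\Theta_k$.

Since $\pi'/\pi\ge-1$ and $g_k$ is nondecreasing, the kernel in the first integral is at most $e^{s-\tau}$. Minkowski's inequality therefore gives
\[
\Big(\sum_k\|\Psi_k(s)\|_{L^2(\mathbb S^{n-1})}^2\Big)^{1/2}\le Ce^{7s/5}.
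\]
By Lemma \ref{lem:modes} and Minkowski's inequality again, $z=\sum_kz_k$ satisfies, for $t\ge0$,
\[
\|z(t,\cdot)\|_{L^2(\mathbb S^{n-1})}\le\kappa(t)\int_0^te^{\frac85(t-s)}Ce^{\frac75s}\ud s+\int_t^\infty e^{-\frac32(s-t)}Ce^{\frac75s}\ud s\le C\kappa(t)e^{\frac85t}.
\]
For $t\le0$ this norm is bounded. Indeed, the modes $k\ge2$ are controlled by the second integral, and the modes $k=0,1$ by $C\int_t^0e^{7s/5}\ud s$.

Thus $L_\varphi z=G$ in the sense of distributions in $\R^n\setminus\{0\}$. In $B_1$ the operator is the Laplacian. Interior estimates show that $z$ is bounded near $0$, so the singularity is removable. Interior Schauder estimates on dyadic annuli, together with \eqref{eq:kappa}, give $\|z\|_{2,\,5/3}\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

Put
\[
\mathcal R(z)=\det(D^2\varphi+D^2z)-f-L_\varphi z .
\]
This is a sum of terms of degree at least two in $D^2z$, whose coefficients are minors of $D^2\varphi$. For $z\in\mathcal X$, the Hessian $D^2z$ is of size $r^{-1/3}$ in the scale invariant H\"older norm. Since $-\frac23+\frac1{100}<-\frac58$, \eqref{eq:kappa} shows that $\mathcal R:\mathcal X\to\mathcal Y$ is a continuous polynomial map with $\mathcal R(0)=0$ and $D\mathcal R(0)=0$. By the inverse function theorem, $z\mapsto z+\mathcal G\mathcal R(z)$ is a diffeomorphism between neighborhoods of $0$ in $\mathcal X$.

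Let $w\in\mathcal X$ be small with $L_\varphi w=0$, and let $z_w$ be its preimage. Then $L_\varphi z_w+\mathcal R(z_w)=0$, that is,
\[
\det D^2(\varphi+z_w)=f .
\]
Also $D^2\varphi\ge C^{-1}(1+r)^{-1/100}I$, so $\varphi+z_w$ is convex. Thus $w\mapsto\varphi+z_w$ embeds a small closed ball of any finite dimensional subspace of $\mathcal X\cap\ker L_\varphi$ into $\Sol(f)$.

If $t_k<\infty$ and $Y$ has degree $k$, then $g_kY$ is a harmonic polynomial in $B_1$. By \eqref{eq:slow}, \eqref{eq:kappa} and Schauder estimates, it belongs to $\mathcal X\cap\ker L_\varphi$. In case (i), choose $\eps_1$ so small that $t_k=0$ for all $k\le m$; then $\dim\Sol(f)\ge m$. In case (ii), every $t_k$ is finite, so $\dim\Sol(f)=\infty$. \qed

\section{Stability under perturbations of finite mass}\label{sec:stable}

We use the following interior estimate of Jin-Tu-Xiong \cite[Theorem 4.4]{JTX1}. Let $n\ge3$ and let $\Omega$ be a convex domain with $B_1\subset\Omega\subset B_n$. Let $\varphi,u\in C(\overline\Omega)$ be convex and equal to the same affine function on $\partial\Omega$, and suppose that $\lambda\le\det D^2\varphi\le\Lambda$. Then
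\begin{equation}\label{eq:JTX}
|u(x)-\varphi(x)|\le C(n,\lambda,\Lambda,\eta)\,|\M u-\M\varphi|(\Omega)^{2/n}\qquad\text{if }\dist(x,\partial\Omega)\ge\eta .
\end{equation}
In \cite{JTX1} the constant depends on a lower bound for the heights of the maximal sections of $\varphi$ at such points $x$. For affine boundary data, this bound is provided by Caffarelli's strict convexity theorem \cite{C90}; see \cite[Chapter 4]{F}. By \eqref{eq:affine}, the estimate holds in every bounded convex domain, with the distance measured after normalization.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Both $f\ud x$ and $\nu$ satisfy (D) with $b=2^{n+2}\Lambda/\lambda$ and some $r_0$. Let $w$ be an entire solution for one of these two measures, and let $\Omega_h=S_h(0,p)$ be a section of $w$ with $h$ large. Let $w_h$ solve the Dirichlet problem in $\Omega_h$ for the other measure, with boundary values $w$.

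By \eqref{eq:T}, the set $\{x:2x\in\Omega_h\}$ lies at normalized distance at least $c$ from $\partial\Omega_h$. So \eqref{eq:JTX} gives $|w_h-w|\le CM^{2/n}$ there. These sets exhaust $\R^n$. By (F1), a subsequence of $w_h$ converges to an entire solution $\hat w$ for the other measure. After adding a constant, we have
\[
\hat w(0)=w(0),\qquad|\hat w-w|\le2CM^{2/n}.
\]
By the last assertion of Lemma \ref{lem:osc}, $\hat w$ is the only such solution that is at bounded distance from $w$ and has the same value at $0$.

We thus obtain two mutually inverse maps between $\Sol(f)$ and $\Sol(\nu)$. If $w_k\to w$, then the $\hat w_k$ are locally bounded. Every limit point is a solution at bounded distance from $w$ with the same value at $0$, and hence equals $\hat w$. So both maps are continuous.
\end{proof}

\end{document}
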